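\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=1.3in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
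\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Low genus curves on adjoint hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n\geq 3$. We prove that a very general member of $|K_X+mL|$ is algebraically hyperbolic for all $m\geq 45n$. Up to the constant factor, this is a conjecture of Moraga and Yeong, and linear growth in $n$ is the best possible. A curve $C$ of low genus forces points on a graph in $X\times C$ to impose few conditions on an adjoint bundle, and we exclude this by constructing log canonical centers compatible with a Galois action. For globally generated $L$ we prove the conjecture with its predicted bound $m\geq 3n+1$.
\end{abstract}
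\maketitle

\section{Introduction}

Consider a smooth complex projective variety $X$ of dimension $n$ with an ample line bundle $L$, and a very general \emph{adjoint hypersurface} $H\in|K_X+mL|$. We ask how small the genus of a curve on $H$ can be in comparison with its degree. Following Demailly \cite{Dem97}, one calls $H$ \emph{algebraically hyperbolic} if there is an $\varepsilon>0$ such that
\[2g(C)-2\geq \varepsilon\deg f^*L\]
for every nonconstant map $f\colon C\to H$ from a smooth projective curve.

For $(X,L)=(\PP^n,\calO(1))$, Clemens and Ein \cite{Cle86,Ein88} showed that this holds when $m\geq 3n+1$, whereas $H$ contains lines when $n\geq3$ and $n+2\leq m\leq 3n-2$. The exact threshold for projective space is now known in every dimension; see \cite{LZ26}. By analogy with Fujita's conjectures, one expects projective space to be the worst case.

\begin{conjecture}[{Moraga--Yeong \cite[Conjecture 1.1]{MY24}}]\label{conj}
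For every $X$ of dimension $n\geq 2$ and every ample $L$, a very general member of $|K_X+(3n+1)L|$ is algebraically hyperbolic.
\end{conjecture}

Moraga and Yeong proved this for toric varieties. It has since been verified for spherical varieties with smooth orbit closures \cite{KS25}, for abelian varieties and several classes of varieties with positive tangent bundle \cite{IMRY25}, and for some subvarieties of homogeneous varieties \cite{DR25}. On an arbitrary $X$, hyperbolicity is known for high multiples of a very ample line bundle \cite{Bro17}. To our knowledge, however, it was open whether Conjecture \ref{conj} holds with $3n+1$ replaced by any function of $n$. Our main theorem says that a linear function suffices.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth complex projective variety of dimension $n\geq3$, let $L$ be ample, and let $m\geq 45n$. If $H\in|K_X+mL|$ is very general, then every nonconstant map $f\colon C\to H$ from a smooth projective curve of genus $g$ satisfies
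\[2g-2\geq \frac{2}{n+1}\deg f^*L.\]
In particular, $H$ is algebraically hyperbolic.
\end{theorem}

In this range $K_X+mL$ is globally generated \cite{Han26,OAI26}, so $H$ is smooth, although our proof does not use this. We do not obtain the constant $3n+1$ for all ample $L$, and in that generality Conjecture \ref{conj} remains open. We do obtain it, on every $X$, when $L$ has no base points.

\begin{theorem}\label{thm:free}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$, let $L$ be ample and globally generated, and let $m\geq 3n+1$. If $H\in|K_X+mL|$ is very general, then every nonconstant map $f\colon C\to H$ from a smooth projective curve of genus $g$ satisfies
\[2g-2\geq (m-3n)\deg f^*L.\]
\end{theorem}

Ample line bundles on spherical varieties are globally generated \cite{Bri89}, so Theorem \ref{thm:free} also removes the hypothesis on orbit closures from \cite{KS25}.

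\subsection{Sketch of the main argument}

A curve on a very general hypersurface deforms along with it. The variational method of Clemens, Ein and Voisin \cite{Cle86,Ein88,Voi96} turns this into a statement about normal bundles; see \cite{Ein91,CLR01} for versions on other ambient varieties. We run the method on a resolution of the subvariety swept out by the deformations, so that no assumption on $T_X$ is needed.

\begin{proposition}\label{prop:quotient}
Let $\calE$ be a line bundle on $X$ with $V=H^0(X,\calE)\neq0$. Suppose that a very general member of $|\calE|$ receives a map of $L$-degree $b>0$ from a smooth projective curve of genus $g$. Then there are a map $f\colon C\to X$ with the same genus and degree, and a quotient bundle $Q$ of $V\otimes\calO_C$ of rank $\rho\leq n-1$, such that the evaluation map $V\otimes\calO_C\to f^*\calE$ factors through $Q$ and
\[\deg Q\leq 2g-2+(\rho+2)b.\]
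\end{proposition}

It remains to bound $\deg Q$ from below. This is quick when $L$ is globally generated, and we give the argument now because it shows what is missing in general.

\begin{proof}[Proof of Theorem \ref{thm:free}]
Take $f$ and $Q$ as in Proposition \ref{prop:quotient} for $\calE=K_X+mL$. Put $k=m-n-1$ and $U=H^0(X,L)$. The bundle $K_X+(n+1)L$ is globally generated \cite[Example 1.8.23]{Laz04}, so it has a section $s$ with $f^*s\neq0$. Multiplication by $s$ maps $\Sym^kU$ to $V$. Let $Q'\subset Q$ be the subsheaf generated by $\Sym^kU$. Since $Q/Q'$ is globally generated, $\deg Q\geq\deg Q'$.

The image of $Q'$ in $f^*\calE$ is isomorphic to $f^*(kL)$. The kernel $Q''$ of this map has rank at most $\rho-1$. It is a quotient of the pullback of $M_k=\ker(\Sym^kU\otimes\calO\to\calO(k))$ from $\PP(U)$. As $M_k(1)$ is globally generated, $\deg Q''\geq-(\rho-1)b$. Therefore $(k-\rho+1)b\leq 2g-2+(\rho+2)b$, and $\rho\leq n-1$ gives the theorem.
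\end{proof}

If $L$ is only ample, then $L,2L,\dots,mL$ may have no sections at all, and nothing replaces $\Sym^kU$. We count sections on the product $X\times C$ instead.

\begin{proposition}\label{prop:graph}
Let $n\geq 3$ and $m\geq45n$. Let $f\colon C\to X$ be a map from a smooth projective curve with $b=\deg f^*L\geq 2n(n+2)$, and let $A$ be a line bundle of degree $2b$ on $C$. Then the multiplication map
\[H^0(X,K_X+mL)\otimes H^0(C,K_C+A)\longrightarrow H^0\big(C,f^*(K_X+mL)+K_C+A\big)\]
has rank at least $3nb$.
\end{proposition}

This map factors through $H^0(C,Q\otimes(K_C+A))$, so Riemann--Roch gives the lower bound on $\deg Q$ that we need.

The map in Proposition \ref{prop:graph} is the restriction of an adjoint bundle on $X\times C$ to the graph $\Gamma$ of $f$. We show that $6nb$ generic points of $\Gamma$ impose at least $3nb$ conditions on it. The number of points is unbounded. But the volume of every subvariety that dominates $C$ also grows linearly with $b$, and the other subvarieties contain at most one of the points. This is why the bound on $m$ does not depend on $f$.

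To separate the points we construct log canonical centers through them. Cutting the centers down one dimension at a time, as Angehrn and Siu do \cite{AS95}, would give a bound quadratic in $n$. In Section \ref{sec:galois} we reach dimension about $\log_2 n$ in a single step. The method is adapted from the proof of Fujita's freeness conjecture in \cite{OAI26}: one minimizes a functional on weighted bases of sections, moves the center of a minimizer to a general point, and applies the Brunn--Minkowski inequality. That proof treats a single point. To treat many, we use that generic points of $\Gamma$ form one Galois orbit, and we choose a strictly convex functional. Its minimizer is unique, hence Galois invariant, and so it behaves in the same way at all the points. Deducing invariance from uniqueness goes back to Kempf \cite{Kem78}, and our source of convexity is the one used in \cite{XZ21}. Transitive Galois actions are also used to study dependent sets of points in \cite[Section 4]{HKM25}. We give complete proofs and quote no result of \cite{OAI26}.

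In Section \ref{sec:cut} we cut the centers down to points and curves. A curve center other than $\Gamma$ may have small degree and still contain many of the points. Such a curve moves in a large family, so it has large genus, and Clifford's theorem shows that half of the points on it impose independent conditions.

\section{Setup and notation}\label{sec:setup}

We work over $\C$ and write line bundles additively. Varieties are irreducible, and $M$ always denotes a smooth projective variety. We use the following conventions:
\begin{itemize}
\item a \emph{valuation} is either trivial or a positive rational multiple of a divisorial valuation on $M$;
\item $a(v)$ is the log discrepancy of $v$ with respect to $M$, which is $0$ for the trivial valuation;
\item centers are closed subvarieties, and $v$ \emph{passes through} $p$ if its center contains $p$;
\item an \emph{lc place} of $(M,\Delta)$ is a nontrivial valuation with $a(v)=v(\Delta)$ such that the pair is lc at the generic point of its center.
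\end{itemize}

Besides Kawamata--Viehweg vanishing, we need five standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F:min} If $(M,\Delta)$ is lc but not klt at $p$, then there is a smallest lc center through $p$, called the \emph{minimal center} at $p$ \cite[Proposition 1.5]{Kaw97}. The same holds for pairs $(M,\fa^c)$, by taking general members of the ideal $\fa$.
\item\label{F:semi} In an algebraic family of ideals or divisors with a marked point, the conditions $\lct\leq c$ and $\lct<c$ are Zariski closed \cite[Theorem 3.1]{DK01}.
\item\label{F:sum} Multiplier ideals satisfy $\mathcal J((\fa_1+\dots+\fa_h)^x)=\sum_{x_1+\dots+x_h=x}\mathcal J(\fa_1^{x_1}\cdots\fa_h^{x_h})$; see \cite{Tak06} and \cite[Corollary 2]{JM08}.
\item\label{F:tie} Suppose that $(M,\Delta)$ is lc with the same minimal center $Z$ at all points of a finite set. Then we may replace $\Delta$ by $(1-\varepsilon)\Delta+\eta D$, with $D$ effective in a fixed ample class and $\varepsilon,\eta>0$ arbitrarily small, so that near these points the pair is lc with a unique prime divisor as lc place, whose center is $Z$. This is tie-breaking; see \cite[Proposition 8.7.1]{Kol07}.
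\item\label{F:kol} Let $\psi\colon E\to Z$ be a surjection of smooth projective varieties, and let $\mathcal N$ be a line bundle numerically equivalent to $K_E+\Delta+\psi^*\Theta$, with $(E,\Delta)$ klt and $\Theta$ an ample $\Q$-divisor. Then $H^1(Z,\psi_*\mathcal N)=0$ \cite[Theorem 10.19]{Kol95}.
\end{enumerate}

We will twice move a valuation to a general point of its center. Let $v=\kappa\ord_E$, where $E$ is a prime divisor on a smooth model of $M$, and suppose its center $W$ has dimension $d\geq1$. Take a general $z\in W$ and a general $y\in E$ above it. Then $W$ is smooth at $z$, the map $E\to W$ is smooth at $y$, and no other exceptional divisor contains $y$. Choose \emph{adapted coordinates} $(u,x,w)$ at $y$ as follows: $u$ is an equation of $E$; the functions $w=(w_1,\dots,w_d)$ come from $M$ and restrict to coordinates on $W$ at $z$; and $x$ denotes the remaining coordinates. If $v$ is trivial, let $y=z$ and let $w$ be a full coordinate system.

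For a function $\varphi$ on $M$ near $z$, the part of its expansion at $y$ not involving $u$ is $\varphi|_W$, a series in $w$ alone. For rational $\varepsilon>0$, let $v_\varepsilon$ be the monomial valuation with weights $\kappa,0,\varepsilon$ on $u,x,w$. Its center is $z$, and
\begin{equation}\label{eq:tilt}
a(v_\varepsilon)=a(v)+d\varepsilon.
\end{equation}

\section{Families of curves and quotient bundles}

In this section we prove Proposition \ref{prop:quotient} and a bound on the dimension of a family of curves. Both follow from one lemma.

Let $\mathcal C\to B$ be a smooth projective family of connected curves of genus $g$ over a smooth variety, and let $\Phi\colon\mathcal C\to M$ be nonconstant on the fibers. For $t\in B$, write $f\colon C\to M$ for the map on the fiber and $N_f$ for the quotient of $f^*T_M/T_C$ by its torsion. The differential of $\Phi$ induces a map $T_tB\otimes\calO_C\to N_f$. Let $Q$ be its image.

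\begin{lemma}\label{lem:family}
Let $P$ be an ample line bundle on $M$. For general $t\in B$ we have $\rk Q\leq\dim M-1$ and
\[\deg Q\leq 2g-2+(\rk Q+2)\deg f^*P.\]
\end{lemma}
\begin{proof}
Let $Y$ be a resolution of the closure of $\Phi(\mathcal C)$, and put $y=\dim Y$. The lift $\mathcal C\dashrightarrow Y$ is defined outside codimension two, hence along the general fiber, where it gives $\tilde f\colon C\to Y$. The map $N_{\tilde f}\to N_f$ is injective, so $Q$ is a subsheaf of $N_{\tilde f}$. By generic smoothness it has full rank $y-1$. Thus
\[\deg Q\leq\deg N_{\tilde f}\leq 2g-2-\deg\tilde f^*K_Y.\]
The pullback of $P$ to $Y$ is nef and big. Hence $h^0(K_Y+jP)=\chi(K_Y+jP)$ for $j\geq1$, and this nonzero polynomial of degree $y$ cannot vanish at all of $j=1,\dots,y+1$. Since the curves cover $Y$, we get $-\deg\tilde f^*K_Y\leq(y+1)\deg f^*P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quotient}]
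The pairs $(s,f)$ with $s\in V$ and $f\colon C\to X$ a nonconstant map satisfying $f^*s=0$ form countably many families. A family containing a pair with $s$ very general dominates $V$. Passing to a subvariety of its base, we obtain a family as above with $B\to V$ \'etale. The genus and the degree are constant on $B$, so we may work with a general member $(s,f)$. Then $T_tB=V$, and Lemma \ref{lem:family} gives the bounds on $Q$.

Since $f^*s=0$, the differential of $s$ defines a map $N_f\to f^*\calE$. Differentiating the identity $f^*s=0$ along $B$ shows that the composite $V\otimes\calO_C\to Q\to f^*\calE$ is the evaluation map, up to sign.
\end{proof}

By Noetherian induction, the locus of integral curves in the Hilbert scheme of $M$ is a countable union of smooth locally closed subvarieties over which the normalizations form a smooth family. We call these \emph{strata}.

\begin{corollary}\label{cor:dim}
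If a stratum $B$ contains a curve $Z$ of geometric genus $\gamma$, and $P$ is an ample line bundle on $M$, then
\[\dim B\leq 2\gamma-2+(\dim M+1)\,P\cdot Z+\dim M-1.\]
\end{corollary}
\begin{proof}
We may assume that $Z$ is general in $B$. The tangent space of $B$ embeds in $\Hom(\mathcal I_Z,\calO_Z)$, and a nonzero homomorphism is nonzero at the generic point of $Z$. So the tangent space embeds in $H^0(Q)$. A globally generated bundle on a curve satisfies $h^0(Q)\leq\deg Q+\rk Q$, and Lemma \ref{lem:family} applies.
\end{proof}

\section{Log canonical centers along a Galois orbit}\label{sec:galois}

In this section $M$ has dimension $r$ and is defined over a subfield $\Bbbk\subset\C$. We fix a finite orbit $S\subset M(\C)$ of $\Aut(\C/\Bbbk)$ and put $N=|S|$. Our goal is the following result.

\begin{theorem}\label{thm:orbit}
Let $\Theta$ be an ample $\Q$-divisor defined over $\Bbbk$, and let $1\leq e\leq r$. Suppose that every subvariety $W\subset M$ of dimension $d\geq e$ satisfies
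\[\Theta^d\cdot W>\left(r+\frac rd\right)^d|S\cap W|.\]
Then there is an effective $\Q$-divisor $\Delta\sim_\Q\Theta$ such that, at every point of $S$, the pair $(M,\Delta)$ is lc but not klt, and its minimal center has dimension less than $e$.
\end{theorem}

Write $\Theta=tP$ with $t\in\Q_{>0}$ and $P$ very ample and defined over $\Bbbk$. Let $R=\bigoplus_kR_k$, where $R_k=H^0(M,kP)$. Fix a large integer $l$ and put $h=\dim R_l$. For nonzero $s\in R_l$, set $D(s)=\frac tl\dv(s)\sim_\Q\Theta$.

A \emph{weight function} is a map $\lambda\colon R_l\setminus\{0\}\to\Q_{\geq0}$ such that each set $\{\lambda\geq x\}\cup\{0\}$ is a linear subspace. A basis $s_1,\dots,s_h$ \emph{diagonalizes} $\lambda$ if each of these subspaces is spanned by basis vectors. The \emph{weights} $\lambda_i=\lambda(s_i)$ do not depend on the basis, up to order. Any two weight functions are diagonalized by a common basis. For $p\in M$ we define
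\[\alpha_p(\lambda)=\inf\{a(v): v\text{ passes through }p\text{ and }v(D(s))\geq\lambda(s)\text{ for all }s\}\in[0,\infty].\]
It is enough to impose these inequalities on a diagonalizing basis.

\begin{lemma}\label{lem:alpha}
Let $s_1,\dots,s_h$ diagonalize $\lambda$, and let $\calP_p$ be the rational polyhedron of all $c\in\R^h_{\geq0}$ such that $(M,\sum c_iD(s_i))$ is lc at $p$. Then
\[\alpha_p(\lambda)=\sup_{c\in\calP_p}\sum c_i\lambda_i.\]
If this number is finite, then the infimum defining it is attained, and among the centers of the valuations attaining it there is a smallest one, denoted $W_p(\lambda)$.
\end{lemma}
\begin{proof}
If $\lambda=0$, only the trivial valuation attains the infimum, and $W_p(\lambda)=M$. Otherwise choose $q>0$ such that $q_i=qt/(l\lambda_i)$ is an integer whenever $\lambda_i>0$. Near $p$, let $\fa$ be the ideal generated by the corresponding powers $s_i^{q_i}$. The inequalities imposed on $v$ say that $v(\fa)\geq q$, so
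\begin{equation}\label{eq:lct}
\alpha_p(\lambda)=q\lct_p(\fa).
\end{equation}
The valuations attaining the infimum are, up to scale, those computing this threshold. The last assertion thus follows from \ref{F:min}.

By \ref{F:sum}, $\lct_p(\fa)$ is the supremum of $\sum x_i$ over all $x_i\geq0$ such that $\sum x_iq_i\dv(s_i)$ is klt at $p$. Substituting $x_i=c_i\lambda_i/q$ gives the formula.
\end{proof}

We minimize the following functional of a weight function $\lambda$ and a rational number $T$:
\[\Psi(\lambda,T)=\max_{p\in S}\alpha_p(\lambda)-T+\frac1{2h}\sum_{i=1}^h(T-\lambda_i)^2.\]

\begin{lemma}\label{lem:min}
The functional $\Psi$ has a unique minimizer $(\lambda,T)$. The function $\lambda$ is diagonalized by a basis $s_1,\dots,s_h$ defined over $\Bbbk$, and $\alpha=\alpha_p(\lambda)$ is independent of $p\in S$. The numbers $c_i=(T-\lambda_i)/h$ are nonnegative with sum $1$. Finally, $\Delta=\sum c_iD(s_i)$ is lc along $S$, and $v(\Delta)=a(v)$ for every valuation $v$ attaining $\alpha_p(\lambda)$ at some $p\in S$.
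\end{lemma}
\begin{proof}
First fix a basis, and extend $\Psi$ to real weights and real $T$ using Lemma \ref{lem:alpha}. The function $\max_p\alpha_p$ is convex and rational piecewise linear. It is finite exactly when $\lambda_i=0$ for each $s_i$ that is nonzero at some point of $S$. There is such an $s_i$, so the quadratic part of $\Psi$ is positive definite on the span of its domain. Hence $\Psi$ has a unique minimizer for this basis, and that minimizer is rational.

As the basis varies, only finitely many collections $(\calP_p)_{p\in S}$ occur, by generic log resolution and Noetherian induction on the variety of bases. So a global minimizer exists. It is unique because two minimizers are diagonalized by a common basis.

The group $\Aut(\C/\Bbbk)$ preserves $\Psi$, so it fixes $\lambda$. The subspaces of $\lambda$ are therefore defined over $\Bbbk$, and we choose the basis over $\Bbbk$. By transitivity, the polyhedra $\calP_p$ for $p\in S$ are then all equal to one polyhedron $\calP$.

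Differentiating in $T$ gives $\sum c_i=1$, and in particular $T>0$. If some $\lambda_i$ exceeded $T$, lowering it to $T$ would decrease $\Psi$. Hence $c_i\geq0$. As a function of the weights, $\max_p\alpha_p$ is the support function of $\calP-\R^h_{\geq0}$, while the quadratic part has gradient $-c$. Minimality thus says that $c\in\calP-\R^h_{\geq0}$ and $\sum c_i\lambda_i=\alpha$. Since $c\geq0$, we get $c\in\calP$. If $v$ attains $\alpha_p(\lambda)$, then $a(v)\geq v(\Delta)\geq\sum c_i\lambda_i=a(v)$.
\end{proof}

We also need to know that quotients of $R$ cannot grow too fast. The ring $R$ is a finite module over a polynomial ring $R'$ in $r+1$ variables of degree one. Say it is generated in degrees at most $k_0$.

\begin{lemma}\label{lem:growth}
For every homogeneous ideal $I\subset R$ and every $j\geq1$ with $l'=l-j-k_0>r$,
\[\dim(R/I)_{l-j}\geq\left(1-\frac{rj}{l'}\right)\dim(R/I)_l.\]
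\end{lemma}
\begin{proof}
The module $R/I$ has a finite filtration with factors $(R'/J)(-i)$, where $0\leq i\leq k_0$. So it is enough to show that $(k+r)\dim(R'/J)_{k-1}\geq k\dim(R'/J)_k$, and to apply this $j$ times. We may assume that $J$ is monomial. Differentiate each monomial of degree $k$ outside $J$ with respect to each variable, and add all the coefficients obtained. The total is $k\dim(R'/J)_k$. Only monomials outside $J$ appear, and each contributes at most $k+r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Take $\lambda,T,\alpha,\Delta$ from Lemma \ref{lem:min}, and put $W_p=W_p(\lambda)$ for $p\in S$. These subvarieties are Galois conjugate, so they have the same dimension. If it is less than $e$, then they are lc centers of $\Delta$ and we are done. So fix $d$ with $e\leq d\leq r$. We will show that $\dim W_p\neq d$ once $l$ is large.

Let $\delta$ be the least integer with $t^d\delta>(r+r/d)^dN$. Choose $\sigma$ such that
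\begin{equation}\label{eq:sigma}
t\sigma>r+r/d\qquad\text{and}\qquad N\sigma^d<\delta.
\end{equation}
Then choose $k\geq\delta$ so large that, with $j=k+N(d+1)$,
\begin{equation}\label{eq:hilb}
\binom{k+d+1}{d+1}-\binom{k-\delta+d+1}{d+1}\geq\frac{N(\sigma j)^d}{d!}.
\end{equation}
None of these choices depends on $l$. Suppose that $\dim W_p=d$.

\smallskip
\emph{Step 1: initial terms.} For each $p\in S$, choose a valuation $v_p$ with center $W_p$ attaining $\alpha_p(\lambda)$. Take a general point $z=(z_p)\in\prod_pW_p$, and adapted coordinates for $v_p$ at a point $y_p$ over $z_p$. Trivializing $P$ near each $z_p$, we expand the elements of $R$ at all the points $y_p$.

A \emph{term} consists of a point $p\in S$ and a monomial in the coordinates at $y_p$. We write it as $(\xi,\omega)$, where $\omega\in\N^d$ is the exponent of $w$, and $\xi$ records $p$ and the other exponents. Its \emph{level} $\ell(\xi)$ is the $v_p$-value of the monomial, and $|\omega|$ is the sum of the entries of $\omega$. Order the terms by level, then by $|\omega|$, then by a fixed order on $S$, and then lexicographically. The \emph{initial term} of a nonzero section $s$ is the smallest term occurring in its expansions. Its level is $\min_pv_p(s)$.

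Let $\Sigma_i(\xi)$ be the set of $\omega$ such that $(\xi,\omega)$ is the initial term of an element of $R_i$. Each $R_i$ has a basis with distinct initial terms, and every initial term occurs in it.

The weight function $\lambda'=\min(T,\min_pv_p(D(\cdot)))$ satisfies $\lambda\leq\lambda'\leq T$ and $\alpha_p(\lambda')\leq\alpha$ for $p\in S$. Hence $\lambda'=\lambda$ by minimality. A basis of $R_l$ with distinct initial terms therefore diagonalizes $\lambda$, and
\begin{equation}\label{eq:prob}
\sum_\xi c(\xi)\,|\Sigma_l(\xi)|=1,\qquad\text{where}\quad c(\xi)=\frac1h\max\left(0,\,T-\frac tl\ell(\xi)\right).
\end{equation}
The rest of the proof estimates the weighted mean
\[\mu=\sum_\xi c(\xi)\sum_{\omega\in\Sigma_l(\xi)}|\omega|\]
from both sides.

\smallskip
\emph{Step 2: multiplication.} Let $\calW=\bigcup_pW_p$. A component $W$ of $\calW$ equals $W_p$ for at most $|S\cap W|$ points $p$. So the hypothesis gives $P^d\cdot\calW\geq\delta$. A general linear projection maps $\calW$ birationally onto a reduced hypersurface of degree at least $\delta$ in $\PP^{d+1}$. By \eqref{eq:hilb}, the restriction $R_k|_\calW$ has dimension at least $N(\sigma j)^d/d!$.

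For $\tau\geq0$, let $R_k^\tau$ consist of the sections whose restriction to $W_q$ vanishes to order at least $\tau$ at $z_q$, for every $q\in S$. Let $b_p(\tau)$ be the dimension of the space of their degree $\tau$ Taylor terms on $W_p$ at $z_p$. Then $\sum_{p,\tau}b_p(\tau)\geq\dim R_k|_\calW$. For general $z$ these numbers take their generic values, which do not depend on $p$ by Galois symmetry. Let $\Lambda_p\subset\N^d$ be the set of lexicographically smallest exponents of the nonzero Taylor terms at $z_p$, for all $\tau$. We conclude that
\[|\Lambda_p|=\sum_\tau b_p(\tau)\geq(\sigma j)^d/d!.\]

For $\omega\in\Lambda_p$, there is a section in $R_k$ whose smallest monomial at $y_p$ is $w^\omega$, and whose restriction to each $W_q$ has order at least $|\omega|$ at $z_q$. For $\omega\in\{0,1\}^d$ there is such a section in $R_{N(d+1)}$, because $N(d+1)P$ separates $d$-jets at $N$ distinct points. Multiplication by either section changes an initial term $(\xi,\omega')$ located at $p$ into $(\xi,\omega'+\omega)$. Hence, for $\xi$ located at $p$,
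\[\Sigma_{l-j}(\xi)+\Lambda_p+\{0,1\}^d\subset\Sigma_l(\xi).\]

Put $\varrho(\xi)=(d!\,|\Sigma_l(\xi)|)^{1/d}$. Thicken each lattice point to a unit cube and apply the Brunn--Minkowski inequality. If $\Sigma_{l-j}(\xi)$ is nonempty, this gives $(d!\,|\Sigma_{l-j}(\xi)|)^{1/d}\leq\varrho(\xi)-\sigma j$. Since $(1-x)^d\leq1/(1+dx)$ for $0\leq x\leq1$, in all cases
\begin{equation}\label{eq:BM}
|\Sigma_{l-j}(\xi)|\leq\frac{\varrho(\xi)}{\varrho(\xi)+d\sigma j}\,|\Sigma_l(\xi)|.
\end{equation}

\smallskip
\emph{Step 3: a lower bound for $\mu$.} For each $x$, the conditions $v_p\geq x$ for all $p\in S$ define a homogeneous ideal of $R$. Its codimension in $R_i$ is $\sum_{\ell(\xi)<x}|\Sigma_i(\xi)|$. The function $c$ is a nonnegative combination of the indicator functions of the sets $\{\ell<x\}$. So Lemma \ref{lem:growth} and \eqref{eq:prob} give
\[\sum_\xi c(\xi)\,|\Sigma_{l-j}(\xi)|\geq1-rj/l'.\]
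Let $\bar\varrho$ be the mean of $\varrho$ for the probability distribution \eqref{eq:prob}. The fraction in \eqref{eq:BM} is concave in $\varrho$, so Jensen's inequality yields $1-rj/l'\leq\bar\varrho/(\bar\varrho+d\sigma j)$. Equivalently,
\[\bar\varrho\geq d\sigma l'/r-d\sigma j.\]

Among subsets of $\R^d_{\geq0}$ of volume $\varrho^d/d!$, the simplex $\{|\omega|\leq\varrho\}$ has the smallest mean coordinate sum, namely $d\varrho/(d+1)$. Applying this to $\Sigma_l(\xi)+[0,1]^d$, we get
\[\mu\geq\frac d{d+1}\bar\varrho-\frac d2\geq\frac{d^2\sigma}{(d+1)r}\,l-O(1),\]
where the implied constant depends only on $d,r,\sigma,j,k_0$. By \eqref{eq:sigma}, for large $l$ and every general $z$ we have
\begin{equation}\label{eq:mu}
t\mu/l>d.
\end{equation}

\smallskip
\emph{Step 4: improving the minimizer.} Take a basis $s_i$ of $R_l$ with distinct initial terms $(\xi_i,\omega_i)$. For small rational $\varepsilon>0$, the valuations of Section \ref{sec:setup} satisfy $v_{p,\varepsilon}(s_i)\geq\ell(\xi_i)+\varepsilon|\omega_i|$ for all $p$ and $i$. Let $\lambda^\varepsilon$ be the weight function diagonalized by this basis with weights
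\[\lambda_i^\varepsilon=\min\left(T,\frac tl\big(\ell(\xi_i)+\varepsilon|\omega_i|\big)\right).\]
By \eqref{eq:tilt} we have $\alpha_{z_p}(\lambda^\varepsilon)\leq\alpha+d\varepsilon$. On the other hand, passing from $\lambda$ to $\lambda^\varepsilon$ lowers the quadratic part of $\Psi$ by $\varepsilon t\mu/l+O(\varepsilon^2)$. So \eqref{eq:mu} gives, for small $\varepsilon$,
\begin{equation}\label{eq:better}
(\alpha+d\varepsilon)-T+\frac1{2h}\sum_i(T-\lambda_i^\varepsilon)^2<\Psi(\lambda,T).
\end{equation}

It remains to move the points $z_p$ back to $S$. Fix a rational $\varepsilon$ and a list of rational weights satisfying \eqref{eq:better}. Consider the set of $z\in\prod_pW_p$ for which some weight function $\lambda''$ with these weights satisfies $\alpha_{z_p}(\lambda'')\leq\alpha+d\varepsilon$ for all $p$. This set is closed, by \eqref{eq:lct}, \ref{F:semi}, and properness of the flag variety of $R_l$. We have shown that countably many such sets cover a dense open subset of $\prod_pW_p$. One of them is therefore the whole product, and so contains the point with $z_p=p$ for all $p$. This gives $\Psi(\lambda'',T)<\Psi(\lambda,T)$, a contradiction.
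\end{proof}

\section{Cutting down centers and extending sections}\label{sec:cut}

Now let $S\subset M$ be any nonempty finite set. We say that an effective $\Q$-divisor $\Delta$ has \emph{type $d$} if the following hold:
\begin{itemize}
\item $(M,\Delta)$ is klt at no point of $S$, and is lc at some point of $S$;
\item at each point of $S$ where the pair is lc, its minimal center has dimension at most $d$.
\end{itemize}
Thus Theorem \ref{thm:orbit} produces a divisor of type $e-1$. The next lemma is the Angehrn--Siu step \cite{AS95}, carried out at all points at once.

\begin{lemma}\label{lem:cut}
Let $\Delta$ have type $d\geq1$. Let $\Theta$ be an ample $\Q$-divisor with $\Theta^d\cdot W>d^d|S\cap W|$ for all subvarieties $W$ of dimension $d$. Then there is a divisor of type $d-1$ that is $\Q$-linearly equivalent to $\Delta+c\Theta$ for some $0\leq c\leq1$.
\end{lemma}
\begin{proof}
Let $S_d$ be the set of $p\in S$ at which $\Delta$ is lc with minimal center $W_p$ of dimension $d$. We may assume that $S_d\neq\emptyset$. Choose a smooth pointed curve $(B,0)$ and maps $z_p\colon B\to W_p$, for $p\in S_d$, such that $z_p(0)=p$ and $z_p(\tau)$ is a general point of $W_p$ for $\tau\neq0$.

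Let $k$ be large and divisible, and let $W$ be one of the $W_p$. By Serre vanishing, there is a space of sections of $k\Theta$ of dimension $k^d(\Theta^d\cdot W)/d!+O(k^{d-1})$ that vanish on the other $W_q$ and restrict injectively to $W$. Vanishing on $W$ to order greater than $kd$ at the points $z_p(\tau)$ with $W_p=W$ imposes at most $|S\cap W|(kd)^d/d!+O(k^{d-1})$ conditions. So there is a nonzero solution over $\C(B)$, and we rescale it to be regular and nonzero at $0$. Summing over $W$ and shrinking $B$, we obtain a family of effective $\Q$-divisors $D_\tau\sim_\Q\Theta$. No member contains any $W_p$, and for $\tau\neq0$ we have $\mult_{z_p(\tau)}(D_\tau|_{W_p})>d$.

Let $v$ be an lc place of $\Delta$ with center $W_p$, and form $v_\varepsilon$ at $z_p(\tau)$. For small $\varepsilon$ we have $a(v_\varepsilon)-v_\varepsilon(\Delta)=d\varepsilon<v_\varepsilon(D_\tau)$. Thus $\Delta+D_\tau$ is not lc at $z_p(\tau)$. By \ref{F:semi}, $\Delta+D_0$ is not lc at $p$.

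Let $c$ be the largest number such that $\Delta+cD_0$ is lc at some point of $S_d$. At such a point $p$, one lc center lies in the support of $D_0$ and another is $W_p$. The minimal center lies in both, so its dimension is less than $d$. At any other point of $S$ where $\Delta+cD_0$ is lc, the old minimal center is still an lc center and has dimension less than $d$. Hence $\Delta+cD_0$ has type $d-1$.
\end{proof}

A divisor of type $1$ produces sections by the method of \cite{Kaw97}. For our purposes it is important to keep track of the genus of the center.

\begin{lemma}\label{lem:extend}
Let $\Delta$ have type $1$. Let $\calL$ and $\calL_1$ be line bundles such that $\calL-\calL_1-\Delta$ is ample and $\calL_1$ has degree at least $2$ on every curve. Then there is a nonempty subset $S'\subset S$ with the following property. Let $\nu$ be the rank of evaluation at $S'$ on the space of sections of $K_M+\calL$ vanishing on $S\setminus S'$. Then either $\nu=|S'|=1$, or $S'$ lies on an integral curve $Z$ of geometric genus $\gamma$ and
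\[\nu\geq\min\left(|S'|/2,\ \gamma-1+\calL_1\cdot Z\right).\]
\end{lemma}
\begin{proof}
We may also assume that $\calL_1$ is nef, as it has positive degree on all curves. Among the minimal centers at the lc points of $S$, choose one, $Z$, of largest dimension. Let $S'$ be the set of lc points of $S$ whose minimal center is $Z$. The other minimal centers do not contain $Z$, so they miss $S'$. Add to $\Delta$ a small multiple of a divisor that contains them and misses $S'$, and then apply \ref{F:tie}. Now $\Delta$ is not lc at any point of $S\setminus S'$. Near $S'$ it is lc with a unique lc place $E$, whose center is $Z$. The class $\calL-\calL_1-\Delta$ is still ample.

On a log resolution $\pi\colon Y\to M$, write $K_Y+E+\Delta_Y=\pi^*(K_M+\Delta)$, and put
\[\mathcal N=\pi^*(K_M+\calL)-\lfloor\Delta_Y\rfloor,\qquad\text{so that}\qquad\mathcal N-E\equiv K_Y+\{\Delta_Y\}+\pi^*(\calL-\Delta).\]
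The ideal $\pi_*\calO_Y(-\lfloor\Delta_Y\rfloor)$ is trivial near $S'$ and vanishes at every point of $S\setminus S'$. So sections of $\mathcal N$ give sections of $K_M+\calL$ vanishing on $S\setminus S'$. By Kawamata--Viehweg vanishing, $H^0(\mathcal N)\to H^0(\mathcal N|_E)$ is surjective. By its relative version, $\pi_*(\mathcal N|_E)$ coincides with $(K_M+\calL)|_Z$ near $S'$. If $Z$ is a point, this gives $\nu=1$.

Suppose that $Z$ is a curve with normalization $\tilde Z$, and let $\psi\colon E\to\tilde Z$ be the induced map. The description of $\pi_*(\mathcal N|_E)$ shows that $G=\psi_*(\mathcal N|_E)$ is a line bundle and that $Z$ is smooth along $S'$. It also shows that $\nu\geq h^0(G)-h^0(G-S')$. By adjunction and \ref{F:kol}, we have $H^1(G-G')=0$ for every line bundle $G'$ on $\tilde Z$ of degree less than $\calL_1\cdot Z$. This vanishing fails for $G'=G-K_{\tilde Z}$. Hence
\[\deg G=2\gamma-2+\beta\qquad\text{with}\quad\beta\geq\calL_1\cdot Z\geq2,\]
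and $h^0(G)=\gamma-1+\beta$.

If $h^0(G-S')=0$, then $\nu\geq h^0(G)$. If $h^1(G-S')=0$, then $\nu\geq|S'|$. In the remaining case, Clifford's theorem gives $h^0(G-S')\leq\gamma+(\beta-|S'|)/2$, so that $\nu\geq(\beta+|S'|)/2-1\geq|S'|/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We first apply the last two sections to the graph of a curve.

\begin{proof}[Proof of Proposition \ref{prop:graph}]
Let $M=X\times C$, and let $\Gamma\subset M$ be the graph of $f$. We write $L$ and $A$ also for their pullbacks to $M$, and $F$ for a fiber of $M\to C$. Put
\[\calL=mL+A\equiv mL+2bF,\qquad \calL_1=3nL+(n+2)F.\]
The map in the statement is the restriction of $H^0(M,K_M+\calL)$ to $\Gamma$.

Stratify the integral curves of $M$ as in Corollary \ref{cor:dim}, with $\Gamma$ as a stratum by itself. Choose a countable algebraically closed field $\Bbbk_0\subset\C$ over which $X,L,C,f,F$ and all the strata are defined. Call a set $S$ of $N$ points of $\Gamma$ \emph{generic} if, listed in any order, it is a $\Bbbk_0$-generic point of $\Gamma^N$. Subsets of a generic set are generic. A generic set is a single Galois orbit over the subfield $\Bbbk=\Bbbk_0(\Sym^N\Gamma)$ of $\C$.

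We prove by induction on $N$ that a generic set of $N\leq6nb$ points imposes at least $N/2$ conditions on $K_M+\calL$. The case $N=6nb$ gives the proposition, and the case $N=0$ is trivial.

\smallskip
\emph{Step 1: a divisor of type $1$.} Let $W\subset M$ be a subvariety of dimension $d$, and let $x,y>0$. Since $L$ is an ample line bundle on $X$, one of the following holds:
\begin{itemize}
\item $W$ lies in a fiber, $(xL+yF)^d\cdot W\geq x^d$, and $|S\cap W|\leq1$;
\item $W$ dominates $C$, $(xL+yF)^d\cdot W\geq dx^{d-1}y$, and $|S\cap W|\leq6nb$.
\end{itemize}
Put $e=2+\lceil\log_2n\rceil$. Then $4\leq e\leq n+1$ and $n\leq2^{e-2}<2n$. For $2\leq d\leq e$, let
\[\Theta_d=x_dL+2^{2-d}bF,\]
where $x_e=8(n+1)$, and for $d<e$ the number $x_d$ is rational and slightly larger than $2d(3n)^{1/(d-1)}$.

We check that $\Theta_e$ satisfies the hypothesis of Theorem \ref{thm:orbit} with $r=n+1$. We have $(r+r/d)^d<3(n+1)^d$, so subvarieties of fibers cause no difficulty. For the other subvarieties it is enough that $d\,8^{d-1}2^{2-e}\geq18n(n+1)$ for $d\geq e$. This holds because the left side is at least $32\cdot4^{e-2}\geq32n^2$.

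For $2\leq d<e$, the divisor $\Theta_d$ satisfies the hypothesis of Lemma \ref{lem:cut}. Indeed, $x_d>d$, and our choice of $x_d$ says exactly that $dx_d^{d-1}2^{2-d}b>d^d\cdot6nb$.

Apply Theorem \ref{thm:orbit}, and then Lemma \ref{lem:cut} for $d=e-1,\dots,2$. We obtain a divisor $\Delta$ of type $1$ such that $\sum_{d=2}^e\Theta_d-\Delta$ is nef.

We claim that $\calL-\calL_1-\sum_d\Theta_d$ is ample. Its coefficient of $F$ is $2^{2-e}b-(n+2)$, which is positive because $b\geq2n(n+2)$. For the coefficient of $L$, note that $2d(3n)^{1/(d-1)}$ equals $12n$ for $d=2$ and is at most $6n$ for $d=3$. For $4\leq d<e$ we have $n>2^{d-2}$, and so
\[\frac{2d(3n)^{1/(d-1)}}n\leq\frac{2d\,(3\cdot2^{d-2})^{1/(d-1)}}{2^{d-2}}<4.6\,d\,2^{2-d}.\]
Since $\sum_{d\geq4}d\,2^{2-d}=5/2$ and $x_e<11n$, we may choose the $x_d$ so that
\[3n+\sum_{d=2}^ex_d<(3+12+6+11.5+11)\,n<m.\]
This proves the claim, and so $\calL-\calL_1-\Delta$ is ample.

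\smallskip
\emph{Step 2: counting conditions.} Take $S'$ and $\nu$ from Lemma \ref{lem:extend}. By induction, $S\setminus S'$ imposes at least $|S\setminus S'|/2$ conditions, and $S$ imposes exactly $\nu$ more. So it suffices to prove that $\nu\geq|S'|/2$. This is clear in the first case of the lemma. In the second case we must show that
\begin{equation}\label{eq:goal}
|S'|\leq2(\gamma-1+\calL_1\cdot Z).
\end{equation}

If $Z=\Gamma$, then $\gamma-1+\calL_1\cdot Z\geq3nb$, and \eqref{eq:goal} follows. Suppose that $Z\neq\Gamma$, and let $B$ be the stratum containing $Z$. Each curve of $B$ meets $\Gamma$ in finitely many points. Hence the $|S'|$-tuples of points of $\Gamma$ lying on some curve of $B$ form a constructible set of dimension at most $\dim B$, defined over $\Bbbk_0$. As $S'$ is generic, $|S'|\leq\dim B$. Corollary \ref{cor:dim} with $P=L+F$ now gives
\[|S'|\leq2\gamma-2+(n+2)(L+F)\cdot Z+n\leq2\gamma-2+2\,\calL_1\cdot Z,\]
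where we used $\calL_1\cdot Z\geq(n+2)(L+F)\cdot Z\geq n+2$. This is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $C\to H$ be a map of $L$-degree $b>0$ from a curve of genus $g$. We must show that $(n+1)(g-1)\geq b$.

We may assume that $b\geq2n(n+2)$. Indeed, if $g\geq1$, composing with an \'etale cover of $C$ multiplies $g-1$ and $b$ by the same arbitrarily large factor. If $g=0$, composing with a self-map of $\PP^1$ makes $b$ large, and the inequality for the composite is a contradiction.

Take $f$ and $Q$ from Proposition \ref{prop:quotient} for $\calE=K_X+mL$, and let $A$ have degree $2b$. The multiplication map of Proposition \ref{prop:graph} factors through $H^0(Q\otimes(K_C+A))$. Since $Q$ is globally generated, $H^1(Q\otimes(K_C+A))=0$. By Riemann--Roch and $\rho\leq n-1$,
\begin{align*}
3nb&\leq\deg Q+\rho(2b+g-1)\\
&\leq2g-2+(n+1)b+(n-1)(2b+g-1)\\
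&=(n+1)(g-1)+(3n-1)b.\qedhere
\end{align*}
\end{proof}

\section{Open problems}

We have not tried to optimize the constant $45$, but a better choice of the divisors $\Theta_d$ cannot reach $3$. In our argument the graph alone already uses about $3nL$, before any center is constructed. By Proposition \ref{prop:quotient}, Conjecture \ref{conj} would follow from a positive answer to the next question. The proof of Theorem \ref{thm:free} gives one when $L$ is globally generated.

\begin{question}
Let $L$ be ample, let $m\geq3n+1$, and let $f\colon C\to X$ be nonconstant. Suppose that the evaluation map of $K_X+mL$ on $C$ factors through a quotient $Q$ of $H^0(K_X+mL)\otimes\calO_C$ of rank $\rho\leq n-1$. Is $\deg Q\geq(m-n-\rho)\deg f^*L$?
\end{question}

Our count of sections involves the genus of $C$. For this reason it does not apply directly to moving curves in a subvariety of $H$ of higher dimension, nor to entire curves.

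\begin{question}
Is there a constant $c$ such that, for every ample $L$ and $m\geq cn$, all subvarieties of a very general $H\in|K_X+mL|$ are of general type? Is there one for which $H$ is Kobayashi hyperbolic?
\end{question}

\end{document}
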